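\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand\ZZ{\mathbb Z}
\newcommand\CC{\mathbb C}
\newcommand\QQ{\mathbb Q}
\newcommand\TT{\mathcal T}
\newcommand\tr{\operatorname{tr}}
\newcommand\mtx[4]{\begin{bmatrix}#1&#2\\#3&#4\end{bmatrix}}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{conj}{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{rem}[prop]{Remark}

\title{Non-fibered knots with monic hyperbolic torsion polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a hyperbolic knot in $S^3$ of genus $g(K)$, and let $\TT_K(t)$ be the twisted Alexander polynomial of the parabolic representation that lifts its holonomy. Dunfield, Friedl and Jackson conjectured that $K$ is fibered if and only if $\TT_K(t)$ is monic. We disprove this by constructing infinitely many non-fibered hyperbolic arborescent knots for which $\TT_K(t)$ is monic and has degree $4g(K)-2$.

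\medskip
Keywords: twisted Alexander polynomial, parabolic representation, hyperbolic knot, fibered knot, mutation.
\end{abstract}

\section{Introduction and statement of the main theorem}

A recurring question about twisted Alexander polynomials is which properties of the classical polynomial $\Delta_K(t)$ they keep, and which of its defects they repair. For the parabolic representations of $2$-bridge knots, this study was begun by Hirasawa and Murasugi \cite{HM} and by Silver and Williams \cite{SW}. A hyperbolic knot $K$ has a preferred parabolic representation, namely the lift of its holonomy to $SL(2,\CC)$ in which meridians have trace $2$. Dunfield, Friedl and Jackson call its twisted Alexander polynomial the \emph{hyperbolic torsion polynomial} $\TT_K(t)$. They computed it for all $313{,}209$ hyperbolic knots of at most $15$ crossings and proposed the following.

\begin{conj}[{\cite[Conjecture 1.4]{DFJ}}]
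For a hyperbolic knot $K$ in $S^3$, $\deg\TT_K=4g(K)-2$. Moreover, $K$ is fibered if and only if $\TT_K$ is monic, that is, has leading coefficient $1$.
\end{conj}

We are concerned with the second assertion. Fibered knots have monic twisted polynomials \cite{GKM}, and the representations with finite image, taken together, detect fiberedness \cite{FV1}. A non-fibered knot can have a monic polynomial for some $SL(2,\CC)$-representation \cite{GM}, so the content of the assertion is that this never happens for the holonomy. The conjecture is known for twist knots \cite{Mo} and for a larger class of $2$-bridge knots \cite{MT}, and its first assertion is known for libroid knots \cite{AD}. The second is still stated as a conjecture in the recent work of Kim and Morifuji \cite{KM}. We show that it is false.

\begin{thmA}
For infinitely many odd integers $n\ge3$ there is a hyperbolic arborescent knot $K$ in $S^3$ such that:\\
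{\rm(1)} $\Delta_K(t)$ has leading coefficient $\pm n$, and hence $K$ is not fibered,\\
{\rm(2)} $\TT_K(t)$ is monic, and\\
{\rm(3)} $\deg\TT_K(t)=4g(K)-2$.
\end{thmA}

Thus $\TT_K$ satisfies both of the conditions that fiberedness imposes on it in \cite[Theorem 1.3]{DFJ}.

Our knots are mutants of a knot of period $n$. The leading coefficient of $\TT_K$ is the determinant of a sum of $n$ matrices, one for each period. Mutations change these matrices separately, while the holonomy outside the mutated tangles stays fixed. We show that for a suitable tangle the available matrices satisfy two linear relations over $\ZZ$, one with positive coefficients and one whose coefficients add up to $1$. These relations, together with vanishing sums of roots of unity, allow us to make the whole sum equal to a single matrix of determinant $1$. The proof is by hand. The knots are very large, and we do not compute their size.

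In Section 2 we describe twisted Alexander polynomials by transfer matrices of tangles, and in Section 3 we compute the first terms of these matrices. Section 4 introduces the knots and their holonomy. In Section 5, Theorem A(2) is reduced to the two relations, which are proved in Sections 6 and 7. Section 8 determines the genus. Two auxiliary lemmas are proved in the Appendix.

\section{Definitions and examples}

Let $\rho:G(K)\to SL(d,\CC)$ be a representation of the group of a knot $K$, where $d$ is \emph{even}. We use the same letter for a meridian and its image. Take a presentation of deficiency one whose generators are meridians, delete the column of a generator $x$ from its Fox matrix, and replace each generator $y$ by the matrix $ty$. The determinant of the result, divided by $\det(1-tx)$, is the twisted Alexander polynomial $\widetilde\Delta_{\rho,K}(t)$ \cite{W}. Since $d$ is even, it is defined up to a power of $t$, with no ambiguity of sign.

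By \emph{the holonomy} of a hyperbolic knot we mean the lift with meridians of trace $2$. Its twisted polynomial, multiplied by a suitable power of $t$, is the Laurent polynomial $\TT_K(t)$, and $\TT_K(t^{-1})=\TT_K(t)$ \cite[Sections 1 and 2]{DFJ}. So it is enough to compute the \emph{lowest} coefficient, and we work over $\CC((t))$.

For a fixed diagram, call a factor \emph{admissible} if it has the form $t^{dk}(1+O(t))$ with $k$ independent of $\rho$. We write $\doteq$ for equality up to an admissible factor. Permuting blocks of size $d$, or changing the sign of a block row, does not change a determinant.

Divide an oriented diagram into edges at all its crossings. Each edge has a Wirtinger meridian, based above the plane. We also give it an unknown vector in $\CC((t))^d$, its \emph{color}. A \emph{tangle} will be a diagram with two strings which enter at the top and leave at the bottom. We denote the meridians at the top, from left to right, by $x,y$ and their colors by $p,q$. At the bottom we use $x',y'$ and $p',q'$. Then $xy=x'y'$. Let $\sigma$ be the crossing with $(x',y')=(xyx^{-1},x)$. Its equations are
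\begin{equation}\label{col}
q'=p,\qquad p'=p+tx(q-p).
\end{equation}
For $\sigma^{-1}$, interchange primed and unprimed letters. These equations say that the affine maps $v\mapsto p+tx(v-p)$ attached to the edges satisfy the Wirtinger relations.

Cut one edge of a knot diagram in two and set the color of one half equal to $0$. The equations of all crossings then form a square system. In the unknowns $(1-tx)p$, and after each equation is multiplied by a matrix of the form $1-tx$, this is the Fox matrix with one column deleted. Hence its determinant is $\doteq\widetilde\Delta_{\rho,K}(t)$.

At the top of a tangle we put
\[
\delta=p-q,\qquad o=p-(1-t^2xy)^{-1}tx(1-ty)\delta,
\]
and we define $\delta',o'$ in the same way at the bottom. The vector $o$ is the fixed point of the product of the two affine maps. The change from $(p,q)$ to $(o,\delta)$ has determinant $1$.

\begin{dfn}
A tangle $T$ has \emph{transfer matrix} $A=A(T)$ if row operations of admissible determinant turn its equations into
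\begin{equation}\label{tra}
o'=o,\qquad \delta'=A\delta,
\end{equation}
together with equations expressing each interior color by $p,q,p',q'$. We call $T$ \emph{positive} if $A=tC+O(t^2)$, and we then write $C=C(T)$.
\end{dfn}

This is a form of the twisted Burau matrix; compare \cite{Co}, and see \cite{Ch} for a tangle computation of this kind for Montesinos links.

\begin{prop}\label{basic}
{\rm(1)} $A(\sigma)=-tx$ and $A(\sigma^{-1})=-(tx')^{-1}$.\\
{\rm(2)} If $T_1T_2$ denotes $T_1$ placed above $T_2$, then $A(T_1T_2)=A(T_2)A(T_1)$.\\
{\rm(3)} If closing $T$ like a braid gives a knot $K$, then $\widetilde\Delta_{\rho,K}(t)\doteq\det(1-A(T))$.
\end{prop}

\begin{proof}
The equations \eqref{col} imply \eqref{tra} with $A=-tx$, and both systems have determinant $1$ in $p',q'$. This proves (1) for $\sigma$, and $\sigma^{-1}$ follows by interchanging primes. For (2), eliminate $o$ and $\delta$ at the middle level. For (3), cut the right closing edge, so that $q=0$ and $p'=p$. We may take $\delta,\delta'$ as the unknowns. The equation $o'=o$ is then $\delta'=\delta$ multiplied by $(1-t^2xy)^{-1}tx(1-ty)$, whose determinant is admissible.
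\end{proof}

\begin{ex}
Let $k\ge1$. The matrices $A(\sigma^k)$ and $A(\sigma^{-k})^{-1}$ are $(-t)^k$ times products of meridians. In particular $\sigma^k$ is positive, and $C(\sigma^k)=0$ for $k\ge2$.
\end{ex}

\section{Transfer matrices of rows}

Let $m$ be odd. Place tangles $T_1,\dots,T_m$ side by side, turn those of even index through $\pi$ in the plane, and join neighboring ends. The orientations match, and we obtain a tangle $\langle T_1,\dots,T_m\rangle$, which we call a \emph{row}. We abbreviate $\langle\sigma^{k_1},\dots,\sigma^{k_m}\rangle$ to $\langle k_1,\dots,k_m\rangle$.

A row has \emph{gaps} $0,1,\dots,m$, with $T_i$ between gaps $i-1$ and $i$. At an even gap we use the letters $x,p$ for the upper edge and $x',p'$ for the lower edge. At an odd gap we use $y,q$ and $y',q'$. Then $xy=x'y'$ for adjacent gaps, so the matrix
\[
a=x'^{-1}x=y'y^{-1}
\]
is the same at all gaps.

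We assume that each $T_i$ is either positive, in which case $\epsilon_i=1$, or a negative power of $\sigma$, in which case $\epsilon_i=-1$. The \emph{height} of gap $i$ is $h_i=\epsilon_1+\dots+\epsilon_i$, and we assume $h_m=1$. Put $\epsilon_0=\epsilon_{m+1}=-1$. With $k=\lfloor h_i/2\rfloor$, define
\[
g_i=a^kxa^{-k}\quad(i\text{ even}),\qquad g_i=a^ky'a^{-k}\quad(i\text{ odd}).
\]
In the letters of its two gaps, $T_i$ gives the equation $o'=o$ and one of
\[
\delta'=D\delta\quad(\text{\emph{first kind}}),\qquad \delta=D\delta'\quad(\text{\emph{second kind}}),
\]
where $D=tD_1+O(t^2)$. It is of the first kind exactly when its odd gap is higher than its even gap.

\begin{lemm}\label{row}
{\rm(1)} Such a row is positive. The difference of any two colors at its gaps is $O(1)\delta$, where $\delta$ refers to the top of the row. If $T_1$ is positive, the upper colors at gaps $0$ and $1$ have difference $(1+O(t))\delta$.\\
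{\rm(2)} For a row of twists,
\begin{equation}\label{C}
C(\langle k_1,\dots,k_m\rangle)=\sum_{i=0}^m\frac{\epsilon_i+\epsilon_{i+1}}2\,g_i-\sum_{|k_i|=1}\epsilon_ig_i .
\end{equation}
\end{lemm}

\begin{proof}
Replace the lower color at each gap by the unknown
\[
\xi_{\rm ev}=((tx')^{-1}-1)(p-p')\quad\text{or}\quad\xi_{\rm od}=(ty'-1)(q-q').
\]
This change has admissible determinant. The equation $o'=o$ of an entry, multiplied by $(tx')^{-1}(1-t^2xy)$, becomes
\begin{equation}\label{xi}
\xi_{\rm od}=\xi_{\rm ev}+(1-a)\delta.
\end{equation}
Since $\delta'=\delta-(p-p')+(q-q')$, it follows that
\[
\delta'=\bigl(a-ty'(1-a)+O(t^2)\bigr)\delta-\bigl(1+tx'+ty'+O(t^2)\bigr)\xi_{\rm ev}.
\]
As $\det a=1$, admissible row operations turn the other equation of the entry into $\delta=G\xi_{\rm ev}$, where
\begin{equation}\label{G}
G=a^{-1}+ta^{-1}(x+y'+D_1)a^{-1}+O(t^2)\quad\text{or}\quad G=-tD_1+O(t^2)
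\end{equation}
for the first and second kind respectively. Conversely, in the presence of \eqref{xi}, any equation $\delta=G\xi_{\rm ev}$ with $G=a^{-1}+O(t)$ is admissibly equivalent to one of the first kind.

Thus each entry expresses $(q,\xi_{\rm od})$ in terms of $(p,\xi_{\rm ev})$ by a power series matrix whose determinant is $\det(1+(1-a)G)=1+O(t)$. We may therefore eliminate the gaps from left to right. The upper color at gap $i$ becomes $p_0-G_i\xi_0$, and $\xi_i=(1+(1-a)G_i)\xi_0$. Here $G_0=0$, and across each entry
\[
G_{\rm od}=G_{\rm ev}+G\,(1+(1-a)G_{\rm ev}).
\]
By \eqref{G} and induction,
\[
G_i=\frac{a^{-k}-1}{1-a}+ta^{-k}\Sigma_ia^{-1}+O(t^2),\qquad k=\lceil h_i/2\rceil,
\]
where the fraction stands for a Laurent polynomial in $a$, and $\Sigma_0=0$. If the even gap of an entry has height $2k$, then according to its kind
\[
\Sigma_{\rm od}-\Sigma_{\rm ev}=a^k(x+y'+D_1)a^{-k}\quad\text{or}\quad -a^kD_1a^{1-k}.
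\]
Since $h_m=1$, we have $G_m=a^{-1}+ta^{-1}\Sigma_ma^{-1}+O(t^2)$. Comparison with \eqref{G} shows that the row is positive, with $C=\Sigma_m-g_0-g_m$. The rest of (1) follows from $\xi_0=G_m^{-1}\delta$.

Now let $T_i=\sigma^{k_i}$. An entry of the first kind contributes $\epsilon_i(g_{i-1}+g_i)$ to $\Sigma_m$. If $|k_i|\ge2$, then $D_1=0$. If $|k_i|=1$, then $g_{i-1}=g_i$, and $D_1$ is $-x$ or $-x'=-xa^{-1}$ according to the kind. In both cases this gives the further term $-\epsilon_ig_i$. At an interior gap with $\epsilon_i=\epsilon_{i+1}$, exactly one adjacent entry is of the first kind. If $\epsilon_i\ne\epsilon_{i+1}$, then both or neither are. An end entry is of the first kind if and only if it is positive. Collecting terms gives \eqref{C}.
\end{proof}

Formula \eqref{C} depends on the order of the twists. It is an algebraic counterpart of the dependence on order in Gabai's study of fibered pretzel links \cite{Ga}.

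\begin{prop}\label{sum}
Let $l>N\ge2$, and let $P_0,\dots,P_{n-1}$ be tangles with $A(P_k)=t^NW_k+O(t^{N+1})$. Put
\[
U(P)=\langle P,\sigma^{-l},\sigma\rangle\,\sigma^{-1},
\]
and let $\hat x_k$ be the lower left meridian of $U(P_k)$. If the closure $K$ of $U(P_0)\cdots U(P_{n-1})$ is a knot, then
\[
\widetilde\Delta_{\rho,K}(t)\doteq\det\Bigl(\sum_{k=0}^{n-1}\hat x_k^{-1}W_k+O(t)\Bigr).
\]
\end{prop}

\begin{proof}
Each $U(P_k)$ has a transfer matrix by Lemma \ref{row}(1). To compute it, drop the index $k$. Let $p,q,p',q'$ be the colors at the ends of the row, let $q_1,q_1'$ and $p_2,p_2'$ be those at gaps $1$ and $2$, and let $p'',q''$ be those at the bottom of $U(P)$. The first two entries give
\[
p'-q_1'=(t^NW+O(t^{N+1}))\delta,\qquad p_2'-q_1'=O(t^l)\delta.
\]
The upper meridian at gap $2$ equals $\hat x$, and the two remaining crossings give
\[
p_2'=q'+t\hat x(q-q'),\qquad p'=q'+t\hat x(q''-q').
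\]
Hence $q''-q=(t^{N-1}\hat x^{-1}W+O(t^N))\delta$. Now $o-q=(1+O(t))\delta$, and $o$ is the same at the top and at the bottom. So in the coordinate $o-q$, the transfer matrix of $U(P)$ is $1-t^{N-1}\hat x^{-1}W+O(t^N)$. Multiply these matrices and apply Proposition \ref{basic}(3).
\end{proof}

\section{The knots $K_n$ and their parabolic representations}

Call a row $\langle k_1,\dots,k_m\rangle$ with $h_m=1$ \emph{basic} if one entry is $\pm1$, at most one is $2$, all others are $\pm3$, and $(k_i,k_{i+1})=(3,-3)$ for some odd $i$. Let $P$ be a product of $N\ge2$ basic rows, which we call its \emph{factors}.

Say that a tangle is \emph{crossed} if it joins the upper left end to the lower right end. A row with at most one uncrossed entry has no closed component, and it is crossed exactly when all its entries are. Choose $l>N$ so that exactly one of $P$ and $\sigma^{-l}$ is crossed. Then $U(P)$ is crossed, and for odd $n\ge3$ the closure of $U(P)^n$ is a knot $K_n$. We number its $n$ periods by $\ZZ/n$. A \emph{rearrangement} of $P$, or of $K_n$, is obtained by permuting the entries within each factor. The $nN$ factors of $K_n$ may be rearranged independently.

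\begin{prop}\label{hyp}
Every rearrangement $K$ of $K_n$ is a hyperbolic arborescent knot, and $\Delta_K(t)$ has leading coefficient $\pm n$.
\end{prop}

\begin{proof}
Let $\rho$ be trivial, with $d=2$. By \eqref{C}, each factor has $C=\pm1$, with a sign independent of the order of its entries. By Proposition \ref{sum}, the lowest coefficient of $(\Delta_K(t)/(1-t))^2$ is $n^2$. So $K$ is neither trivial nor a torus knot. It is arborescent by construction. By the theorem of Bonahon and Siebenmann \cite[Theorem 1.5]{FG}, a non-hyperbolic arborescent knot is trivial or a torus knot.
\end{proof}

From here through Section 7, $\rho$ is the holonomy.

\begin{lemm}\label{ess}
In any rearrangement of $K_n$, the Conway spheres around the following are incompressible: two adjacent entries of a factor, both different from $\pm1$; one factor, or two adjacent factors; $k$ consecutive periods, where $0<k<n$.
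\end{lemm}

For a proof, see Appendix (I). It follows that no two of the four meridians on such a sphere commute. We call the number $2-\tr(xy)$ associated to a twist its \emph{parameter}.

\begin{lemm}\label{mut}
{\rm(1)} The holonomy of a rearrangement can be chosen to agree with that of $K_n$ on all edges not interior to a factor. Each twist keeps its parameter.\\
{\rm(2)} In $K_n$, equal entries of a factor have equal parameters. So do equal entries of two adjacent equal factors.\\
{\rm(3)} There is $\Theta\in SL(2,\CC)$ which conjugates the meridians of each period of $K_n$ to those of the next. Its order in $PSL(2,\CC)$ is $n$.
\end{lemm}

\begin{proof}
We use Ruberman's theorem \cite{Ru} (see also \cite[Section 2]{MP}): a mutation along an incompressible Conway sphere of a hyperbolic knot is realized by cutting the complement and regluing it by an isometry. So the new holonomy is the old one outside the sphere, and inside it is conjugate to the old one transported by the rotation.

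Two adjacent entries of a factor are interchanged by rotating the pair about the vertical axis in the plane. This is such a mutation, unless one entry is $\pm1$. In that case the interchange is a flype, which is an isotopy supported in the ball around the pair. Either move preserves the parameter of each twist. This proves (1).

By these moves we can interchange two equal entries of a factor. We can also interchange two adjacent equal factors by one mutation, about the horizontal axis. In both cases the resulting diagram is again that of $K_n$. Its holonomy is unique up to conjugacy by Mostow--Prasad rigidity, and (2) follows.

Rigidity, applied to the rotation of the diagram through $2\pi/n$, gives $\Theta$ with $\Theta^n=\pm1$. If $\Theta^k=\pm1$ with $0<k<n$, then two meridians on the sphere around $k$ periods would be equal, contrary to Lemma \ref{ess}.
\end{proof}

Next we compute the matrices $g_i$. We describe Riley's parabolic matrices \cite{Ri} by vectors, as in \cite{JK}. For $u,v\in\CC^2$ let $u\wedge v$ be their determinant, and put $\tau_u(v)=v+(u\wedge v)u$. Every meridian is $\tau_u$ for a vector $u$ that is unique up to sign, and
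\[
\tr(\tau_u\tau_v^{\pm1})=2\mp(u\wedge v)^2.
\]

Fix a factor, possibly rearranged, and choose $\lambda$ with $\lambda^2=\tr a-2$. By Lemma \ref{ess}, $\lambda\ne0$. Put $B=(a-1)/\lambda$. Then
\[
\tr B=\lambda,\qquad\det B=-1,\qquad B^2=1+\lambda B=a.
\]
At an even gap write $x=\tau_u$ and $x'=\tau_{u'}$ with $u\wedge u'=\lambda$. Then $au=u+\lambda u'$, and so $u'=Bu$. The algebra $\CC[B]$ has the conjugation $\bar B=-B^{-1}$, and $\theta\bar\theta=\det\theta$. For $s^3-s=\lambda$ put
\[
R(s)=\frac{1+sB}{s^2-1}.
\]
This matrix has determinant $1$.

\begin{lemm}\label{pos}
If the factor has an entry $2$, we can take $\lambda$ to be its parameter, and we do so. There are roots $s\ne r$ of $X^3-X=\lambda$ such that the entries $3$ and $-3$ have parameters $s^2$ and $r^2$. Put
\[
R_{\pm1}=1,\qquad R_2=(1+B)/\sqrt\lambda,\qquad R_3=R(s),\qquad R_{-3}=R(r)^{-1}.
\]
If $g_0=\tau_u$, then $g_i=\tau_{\theta_iu}$, where $\theta_i=R_{k_1}\cdots R_{k_i}$. With $\kappa=\theta_m$, the meridians at the ends of the factor are
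\begin{equation}\label{ends}
x=\tau_u,\qquad y=\tau_{B^{-1}\kappa u},\qquad x'=\tau_{Bu},\qquad y'=\tau_{\kappa u}.
\end{equation}
\end{lemm}

\begin{proof}
Consider an entry $\pm k$ of the first kind, where $k>0$. Write $y=\tau_{u_0}$, $x=\tau_{u_1}$ and $s=u_0\wedge u_1$. Put $u_{j+1}=-\tau_{u_j}u_{j-1}=su_j-u_{j-1}$. Then $y'=\tau_{u_k}$ and $x'=\tau_{u_{k+1}}$.

If $k=2$, then $u_1\wedge u_3=s^2$. So we can take $\lambda=s^2$, and $u_2=(u_1+Bu_1)/s$. If $k=3$, then $u_1\wedge u_4=s^3-s$, which equals $\lambda$ for a suitable sign of $u_0$. Then $u_3=(u_1+su_4)/(s^2-1)=R(s)u_1$. Thus $y'=\tau_{Ru_1}$, where $R=1,R_2,R(s)$ for $k=1,2,3$.

For an entry of the second kind, interchange primes. This replaces $B$ by $\bar B$ and gives $y=\tau_{R^{-1}Bu_1}$. Since $\tau_{Bv}=\tau_va^{-1}$ for $v=R^{-1}u_1$, we get $y'=ay=\tau_{aR^{-1}u_1}$. For both kinds, therefore, the vector of $g_i$ is multiplied by $R$ on passing from the lower gap to the higher one. With Lemma \ref{mut}, this proves the formulas.

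Finally, if $s=r$, then the two upper meridians on the sphere around the pair $(3,-3)$ in the basic row would be equal. This contradicts Lemma \ref{ess}.
\end{proof}

Since $s\ne r$, the point $(s,r)$ lies on the conic
\[
\Gamma:\quad s^2+sr+r^2=1.
\]
The origin, which corresponds to the trivial representation, is not on $\Gamma$. This is what will allow the holonomy to behave differently from the trivial representation.

For $\theta=\alpha+\beta B$ write $\alpha(\theta)=\alpha$ and $[\theta]=u\wedge\theta u=\lambda\beta$. For $\theta,\phi\in\CC[B]$ of determinant $1$ we have $[\theta^{-1}]=-[\theta]$ and
\begin{equation}\label{br}
\begin{gathered}
(\tr\theta)^2=4+(1+4\lambda^{-2})[\theta]^2,\\
[\theta\phi]+[\theta\phi^{-1}]=[\theta]\tr\phi,\qquad [\theta\phi]^2-[\theta]^2=[\phi][\theta^2\phi].
\end{gathered}
\end{equation}
These polynomial identities follow from $\lambda(\theta-\bar\theta)=[\theta](B-\bar B)$. Put $z=s+r$, $S=R(s)R(r)^{-1}$ and $w=[S]$. On $\Gamma$ we have $s^2-1=-rz$ and $r^2-1=-sz$, whence
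\begin{equation}\label{z}
sr=z^2-1,\qquad\lambda=z(1-z^2),\qquad w=\frac{r-s}z,\qquad w^2=\frac4{z^2}-3.
\end{equation}

\section{Restatement of Theorem A}

Let $\pi$ be a rearrangement of a product of consecutive factors in period $0$ of $K_n$. Let $W_\pi$ be the product of the matrices $C$ of the rearranged factors, in the order of Proposition \ref{basic}(2). By \eqref{C} and Lemmas \ref{mut} and \ref{pos}, it does not depend on how the other factors are rearranged. The same rearrangement in period $k$ gives $\Theta^kW_\pi\Theta^{-k}$. We write $\pi_0$ for the original arrangement.

\begin{prop}\label{main}
There are products $P'$ and $P''$ of basic rows, each with $\det W_{\pi_0}=1$, such that the following hold for $P=P'P''$ and all odd $n\ge3$.\\
{\rm(1)} The rearrangements of $P'$ satisfy $\sum m'_\pi W_\pi=0$, for integers $m'_\pi\ge0$ with $m'_{\pi_0}>0$.\\
{\rm(2)} The rearrangements of $P''$ satisfy $\sum r''_\pi W_\pi=0$, for integers $r''_\pi$ with $\sum r''_\pi=1$.\\
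The coefficients do not depend on $n$.
\end{prop}

We also need an elementary lemma, proved in Appendix (II).

\begin{lemm}\label{part}
Let $\Pi$ be a finite set with an element $\pi_0$. Put $e_{\pi_0}=1$ and $e_\pi=0$ otherwise. Let $m_\pi>0$ and $r_\pi$ be integers with $\sum r_\pi=1$. For infinitely many odd $n$ there are integers $L,c$ and a partition of $\ZZ/n$ into sets $I_\pi$, $\pi\in\Pi$, such that
\[
|I_\pi|=e_\pi+Lm_\pi+cr_\pi,\qquad\sum_{k\in I_\pi}\zeta^k=e_\pi-r_\pi
\]
for every primitive $n$-th root of unity $\zeta$.
\end{lemm}

\begin{proof}[Proof of Theorem A(1) and (2), assuming Proposition \ref{main}]
Let $\Pi$ be the set of rearrangements $\pi=(\pi',\pi'')$ of $P'P''$ with $m'_{\pi'}>0$. Put $m_\pi=m'_{\pi'}$. Put $r_\pi=r''_{\pi''}$ if $\pi'=\pi_0$, and $r_\pi=0$ otherwise. Since $W_\pi=W_{\pi''}W_{\pi'}$,
\begin{equation}\label{two}
\sum m_\pi W_\pi=0,\qquad\sum r_\pi W_\pi=0.
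\end{equation}
Take $n$ and $I_\pi$ from Lemma \ref{part}. Let $K$ be obtained from $K_n$ by applying $\pi$ in each period $k\in I_\pi$. Part (1) is Proposition \ref{hyp}. The matrix in Proposition \ref{sum} is
\[
\sum_{\pi\in\Pi}\ \sum_{k\in I_\pi}\Theta^k\,\hat x_0^{-1}W_\pi\,\Theta^{-k}.
\]
By Lemma \ref{mut}(3), conjugation by $\Theta$ is diagonalizable on $2\times2$ matrices, with eigenvalues $1,1,\zeta,\zeta^{-1}$ for a primitive $n$-th root $\zeta$. Project the sum to each eigenspace, and use Lemma \ref{part} and \eqref{two}. We find that the sum equals $\hat x_0^{-1}W_{\pi_0}$, which has determinant $1$. Hence $\TT_K(t)$ is monic.
\end{proof}

\section{Proof of Theorem A (I): Proposition \ref{main}(1)}

We use palindromic rows. For $e=0,1$ and an integer $m=m_e\ge2$, let $Z_{e,j}$ be the palindromic row whose middle entry is $(-1)^e$ and whose right half is given below. Here $\pm$ stands for $\pm3$.
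\[
\begin{array}{c|l|l}
j&e=0&e=1\\\hline
0&({-}{+})^m&({+}{-})^m{+}\\
1&({+}{-})({-}{+})^{m-1}&({-}{+})({+}{-})^{m-1}{+}\\
2&({+}{-})^2({-}{+})^{m-2}&({-}{+})^2({+}{-})^{m-2}{+}\\
3&{-}{-}{+}{+}({-}{+})^{m-2}&{+}{+}{-}{-}({+}{-})^{m-2}{+}
\end{array}
\]
The row $Z_e=Z_{e,0}$ is basic, and each $Z_{e,j}$ is a rearrangement of it. In this section $i=\sqrt{-1}$. Put $\eta=1-2i/\lambda$, $\phi_0=R(r)^{-1}$ and $\phi_1=R(s)$. Define rational functions on $\Gamma$ by
\begin{gather*}
f_{e,1}=1+\eta[S]^2,\qquad f_{e,2}=1+\eta[S^2]^2,\qquad f_{e,3}=1+\eta([\phi_e]^2-[\phi_eS]^2),\\
\nu_e=\lambda\,\alpha(\kappa),\qquad\text{where }\kappa=R(s)^{2e}S^{2m_e}.
\end{gather*}
Changing the sign of $\lambda$ changes the signs of $B,s,r$ and $\nu_e$, and leaves all the brackets above unchanged. In \eqref{ends} we have $u\wedge B^{-1}\kappa u=Bu\wedge(-\kappa u)=\nu_e$. So $\nu_e^2=2-\tr(xy)\ne0$ for a factor $Z_e$.

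\begin{lemm}\label{comm}
For a factor $Z_e$, put $J=(2-x-y)/\nu_e$ and $J'=(2-x'-y')/\nu_e$. Then $J^2=-1$, $\det C(Z_e)=1$, and
\[
C(Z_e)J=J'C(Z_e),\qquad C(Z_{e,j})=C(Z_e)\,f_{e,j}(J)\quad(j=1,2,3),
\]
where $f_{e,j}(J)$ is obtained from $f_{e,j}$ by replacing $\eta$ with $1-2J/\lambda$.
\end{lemm}

\begin{proof}
Put $\psi=R(s)^eS^{m}$, so that $\kappa=\psi^2$. The vector at the middle entry is $c=\psi u$. The matrix $J$ sends $u$ to $v=B^{-1}\kappa u$ and $v$ to $-u$. So does the map $\theta c\mapsto B^{-1}\bar\theta c$, which therefore equals $J$. In the same way $J'(\theta c)=B\bar\theta c$. In the basis $c,Bc$,
\[
\tau_c=\mtx1\lambda01,\qquad J=\mtx{-\lambda}{-1-\lambda^2}1\lambda,\qquad J'=\mtx0{-1}10 .
\]
Hence $\tau_cJ=J'\tau_c$. For $\theta=\alpha+\beta B$ of determinant $1$ we have
\[
\tau_{\theta c}=1+\lambda\mtx{-\alpha\beta}{\alpha^2}{-\beta^2}{\alpha\beta},\qquad\theta^{-1}=\alpha+\lambda\beta-\beta B,
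\]
and so
\[
E(\theta):=\tau_{\theta c}+\tau_{\theta^{-1}c}-2\tau_c=\lambda\beta^2\mtx\lambda{2+\lambda^2}{-2}{-\lambda}=[\theta]^2\,\tau_c\,(1-2J/\lambda).
\]
By \eqref{C} and Lemma \ref{pos}, the matrices $(-1)^{e+1}C(Z_{e,j})$ for $j=0,1,2,3$ are
\[
\tau_c,\qquad\tau_c+E(S),\qquad\tau_c+E(S^2),\qquad\tau_c+E(\phi_e)-E(\phi_eS).\qedhere
\]
\end{proof}

We now show that the $f_{e,j}$ cannot all be non-negative. Let $\overline\Gamma$ be the projective conic. Call a point of $\overline\Gamma$ \emph{exceptional} if $w=0$, $\lambda=2i$ or $z=0$ there. Call a function a \emph{witness} at a point if its value there lies in $\CC\setminus[0,\infty)$.

\begin{lemm}\label{wit}
Fix $e$. At a non-exceptional point with $\lambda\ne0$, one of $f_{e,1},f_{e,2},f_{e,3}$ is a witness. At a non-exceptional point with $\lambda=0$, the function $f_{e,1}$ has a pole and $f_{e,2}/f_{e,1}^3$ is a witness.
\end{lemm}

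\begin{proof}
By \eqref{br},
\begin{equation}\label{f}
\begin{gathered}
f_{e,1}=1+\eta w^2,\qquad f_{e,2}=1+\eta w^2(\tr S)^2,\qquad f_{e,3}=1-\eta w[\phi_e^2S],\\
(\tr S)^2=4+\eta(2-\eta)w^2.
\end{gathered}
\end{equation}
At $z=\infty$ we have $\eta=1$ and $w^2=-3$, so $f_{e,1}=-2$. At $z=\pm1$, the function $\eta$ has a pole and $w^2=1$. Then $f_{e,1}\sim\eta$ and $f_{e,2}\sim-\eta^3$, so $f_{e,2}/f_{e,1}^3=-1$.

At any other non-exceptional point, $\lambda$ and $\eta w^2$ are finite and non-zero. Suppose that the three values $f_{e,j}$ are real. Then \eqref{f} shows in turn that $\eta w^2$, $(\tr S)^2$, $\eta$ and $w^2$ are real. So $\lambda$ is purely imaginary and $z^2$ is real. By \eqref{z}, $z$ is purely imaginary and $w^2<0$. Since $(s-r)^2=4-3z^2>0$, the complex conjugate of $(s,r)$ is $(-r,-s)$.

It follows that $[R(s)^2S]/w$ and $[R(r)^{-2}S]/w$ are complex conjugates. One of them is real, because $f_{e,3}$ is, and hence they are equal. By \eqref{br},
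\[
0=[R(s)^2S]-[R(r)^{-2}S]=[R(s)R(r)]\,\tr(S^2).
\]
The coefficient of $B$ in $(1+sB)(1+rB)$ is $z+sr\lambda=z^3(2-z^2)\ne0$. So $\tr(S^2)=0$, that is, $\eta(2-\eta)w^2=-2$. As $w^2<0$, we get $0<\eta<2$, and $f_{e,1}=1-2/(2-\eta)<0$.
\end{proof}

The exceptional points are dealt with by using $Z_0$ and $Z_1$ together.

\begin{lemm}\label{polya}
We can choose $m_0,m_1$ and a polynomial $\Phi$ in six variables, with non-negative integer coefficients and $\Phi(0)>0$, so that
\[
\Phi\bigl(f_{0,1}(Q_0),f_{0,2}(Q_0),f_{0,3}(Q_0),f_{1,1}(Q_1),f_{1,2}(Q_1),f_{1,3}(Q_1)\bigr)=0
\]
for all points $Q_0,Q_1\in\Gamma$ with $\lambda\ne0$ and $\nu_0(Q_0)=\nu_1(Q_1)$.
\end{lemm}

\begin{proof}
\emph{Step 1.} We evaluate $\nu_e$ at the exceptional points.

If $w=0$, then $s=r$, $3s^2=1$, $\lambda^2=4/27$ and $S=1$. So $\nu_0=\lambda$, while $\nu_1=\lambda(1+s^2)/(s^2-1)^2=3\lambda$.

If $\lambda=2i$, then $(B-i)^2=0$ and $S=\pm(1+\mu(B-i))$, with $\mu\ne0$ because $w\ne0$. So at each of these finitely many points, $\nu_e$ is a non-constant linear function of $m_e$. We can therefore choose first $m_1$ and then $m_0$ so large that $\nu_0$ and $\nu_1$ take disjoint finite sets of values in $\CC$ on $\{w=0\}\cup\{\lambda=2i\}$.

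Near $z=0$, put $\chi=2i/\lambda$. Then $\eta\sim-\chi$ and $w^2\sim-\chi^2$. So $f_{e,1}\sim\chi^3$ and $f_{e,2}\sim\chi^7$, and hence $\chi_e:=f_{e,2}/f_{e,1}^2\sim\chi$. At $z=0$ we have $s=-r=\pm1$ and $B^2=1$, and the coefficients of $\lambda R(s)$ and of $-\lambda R(r)^{-1}$ tend to those of $s(1+sB)$. As $(1+sB)^2=2(1+sB)$ there, we obtain
\begin{equation}\label{asym}
\nu_e\sim(2/\lambda)^{4m_e+2e-1}\sim(-1)^e\,i\,\chi_e^{\,4m_e+2e-1}.
\end{equation}
In particular $\nu_e$ has a pole at $z=0$.

\emph{Step 2.} The equation $\nu_0(Q_0)=\nu_1(Q_1)$ defines a curve in $\overline\Gamma\times\overline\Gamma$, each component of which maps onto both factors. Let $\mathcal C$ be its normalization, and regard the $f_{e,j}$ as six functions on $\mathcal C$. We claim that at each point of $\mathcal C$ some Laurent monomial in these functions is a witness, and that one of the six functions is a witness wherever all six are finite.

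If $Q_0$ or $Q_1$ is not exceptional, this is Lemma \ref{wit}. Otherwise $z=0$ at both points, by Step 1. Then $f_{0,1}$ has a pole, and $\chi_0^{4m_0-1}/\chi_1^{4m_1+1}$ takes the value $-1$ by \eqref{asym}.

\emph{Step 3.} Let $c_1,\dots,c_k$ be the points of $\mathcal C$ where some $f_{e,j}$ has a pole. Write a witness at $c_h$ as a quotient $V_h/V_h'$ of two monomials with non-negative exponents. Consider the following finite list of monomials: the constant $1$, the six functions, and all products
\[
f_{e,j}^L\,V_1''\cdots V_k'',\qquad V_h''\in\{V_h,V_h'\}.
\]
For large $L$, the highest order of pole at $c_h$ is attained by two members of the list whose quotient is $V_h/V_h'$. The list thus defines a map from $\mathcal C$ to a projective space whose image contains no point with real non-negative coordinates.

The image is a projective algebraic set defined over $\QQ(i)$. Let $F_1,F_2,\dots$ be finitely many forms of equal degree over $\QQ(i)$ that define it. Then $\sum F_h\overline{F_h}$, where the bar conjugates coefficients, is a rational form that vanishes on the image. It is positive at every non-zero vector with non-negative coordinates. By P\'olya's theorem \cite[Theorem 56]{HLP}, the product of such a form with a high power of the sum of the variables has all its coefficients positive. Clear denominators and substitute the monomials of the list for the variables. This gives $\Phi$, and $\Phi(0)>0$ because $1$ is in the list.
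\end{proof}

\begin{proof}[Proof of Proposition \ref{main}(1)]
Let $P'=Z_0^LZ_1^L$ with $L=\deg\Phi$. The product $xy$ is the same at the top of all factors. Fix a square root $\nu$ of $2-\tr(xy)$, and choose the sign of $\lambda$ in each factor so that $\nu_e=\nu$. By Lemma \ref{mut}(2), all factors $Z_e$ then give the same point $Q_e\in\Gamma$. The matrix $J'$ of each factor is the matrix $J$ of the next.

Suppose that $\pi$ changes $n_{e,j}$ of the factors $Z_e$ into $Z_{e,j}$, for $j=1,2,3$. By Lemma \ref{comm}, $\det W_{\pi_0}=1$ and
\[
W_\pi=W_{\pi_0}\prod_{e,j}f_{e,j}(J)^{n_{e,j}},
\]
where $J$ belongs to the first factor. Every monomial of $\Phi$ arises in this way. On the eigenspace $J=i$, the matrix $f_{e,j}(J)$ acts as $f_{e,j}(Q_e)$. On the eigenspace $J=-i$ it acts as $f_{e,j}(-Q_e)$. Lemma \ref{polya} applies to both $(Q_0,Q_1)$ and $(-Q_0,-Q_1)$. Hence $\Phi$ vanishes on the six matrices $f_{e,j}(J)$, and its coefficients give the required relation.
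\end{proof}

\section{Proof of Theorem A (II): Proposition \ref{main}(2)}

Let $P''=Z_2^L$, where $L$ is to be chosen and $Z_2$ is the first of the rows
\[
\langle2,-1,3,-3,3\rangle,\qquad\langle3,-1,2,-3,3\rangle,\qquad\langle2,-3,3,-1,3\rangle.
\]
Let $C_0,C_1,C_2$ be the matrices $C$ of these three arrangements of the first factor of $P''$. By \eqref{C} and Lemma \ref{pos},
\[
C_0=\tau_{R_2u},\qquad C_1=\tau_{R(s)u},\qquad C_2=\tau_{R_2Su}.
\]
Let $F\in SL(2,\CC)$ send $u$ to $Bu$ and $B^{-1}\kappa u$ to $-\kappa u$. By \eqref{ends}, it conjugates $(x,y)$ to $(x',y')$.

The second factor has the same $\lambda,s,r$ as the first, by Lemma \ref{mut}(2). So the matrix which takes $(u,Bu)$ to the corresponding basis of the second factor conjugates $x,y,x',y'$ and the $C_j$ to their counterparts. This matrix is $\pm F$, since $x$ and $y$ are non-commuting parabolics. The same holds for the later factors. Put $M_j=F^{-1}C_j$. If $\pi$ uses arrangement $j_h$ in factor $h$, then
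\begin{equation}\label{word}
W_\pi=F^LM_{j_L}\cdots M_{j_1}.
\end{equation}
In particular $\det W_{\pi_0}=1$. We first find a relation in which $M_0^{-1}$ is allowed.

\begin{lemm}\label{unit}
Put $H_j=M_jM_0^{-1}$. There are integers $c_{hk}$, independent of $n$ and $L$, such that $\sum_{h,k\ge0}c_{hk}H_1^hH_2^k=0$ and $\sum c_{hk}=1$. Only finitely many of them are non-zero.
\end{lemm}

\begin{proof}
We have $\tr H_j=2+w_j^2$, where
\[
w_1^2=(R_2u\wedge R(s)u)^2=\frac{s(s-1)}{s+1},\qquad w_2^2=[S]^2=\frac4{z^2}-3.
\]
Put $b=1+w_1^2$ and $c=3+w_2^2$. Then $s^2-bs+1-b=0$ and $s^2-zs+z^2-1=0$. Eliminating $s$ gives
\[
z^4+(b^2+b-3)z^2+4-4b=bz(z^2-b).
\]
Square this and substitute $z^2=4/c$. We obtain
\[
4\bigl(4+(b^2+b-3)c-(b-1)c^2\bigr)^2-b^2c\,(4-bc)^2=0.
\]
The left side is an integer polynomial $\sum\gamma_{hk}w_1^{2h}w_2^{2k}$ with $h,k\le4$. Its constant term is its value at $b=1$, $c=3$, which is $4-3=1$. By the Cayley--Hamilton theorem, $(H_j-1)^2=w_j^2H_j$. Therefore
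\[
\sum_{h,k}\gamma_{hk}\,(H_1-1)^{2h}H_1^{4-h}\,(H_2-1)^{2k}H_2^{4-k}=0.
\]
When this is expanded, the sum of the coefficients is $\gamma_{00}=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}(2)]
We have $C_0u=u-[R_2]R_2u=-Bu$, and so $M_0u=-u$. Thus $-M_0$ is unipotent, and the operator $V\mapsto M_0VM_0^{-1}-V$ on $2\times2$ matrices has cube zero. This says that
\[
M_0^{-1}V=(3VM_0^2-3M_0VM_0+M_0^2V)\,M_0^{-3}
\]
for every $V$. Use this identity, starting from the right, to move every $M_0^{-1}$ in the relation of Lemma \ref{unit} to the right end of its word. Each step preserves the exponent sum of a word, which is $0$, and the sum of the coefficients, which is $1$. Finally multiply on the right by $M_0^L$, with $L$ large enough to remove all inverses. The result is a relation among positive words of length $L$ in $M_0,M_1,M_2$ whose coefficients add up to $1$. The rewriting is formal, so neither $L$ nor the coefficients depend on the values of the matrices. Now apply \eqref{word}.
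\end{proof}

This completes the proof of Theorem A(1) and (2).

\section{The genus and a remaining conjecture}

\begin{proof}[Proof of Theorem A(3)]
Let $K$ be one of the knots of Section 5. Compute all twisted polynomials from one fixed presentation, and let $\operatorname{ord}$ denote the order at $t=0$. Proposition \ref{sum} holds for every $\rho:G(K)\to SL(d,\CC)$ with $d$ even. It gives an integer $k$, independent of $\rho$, such that $\operatorname{ord}\widetilde\Delta_{\rho,K}\ge dk$. Equality holds for the holonomy.

By duality for twisted torsion \cite{FKK} (see also \cite[Sections 2.5 and 2.6]{DFJ}), there is an integer $k'$, depending only on the presentation, such that $\widetilde\Delta_{\rho,K}(t)=\pm t^{dk'}\widetilde\Delta_{\rho,K}(t^{-1})$ whenever $\rho$ is isomorphic to its dual. If $\rho$ is self-dual and $\widetilde\Delta_{\rho,K}\ne0$, then
\[
\frac1d\deg\widetilde\Delta_{\rho,K}\le k'-2k=\frac12\deg\TT_K .
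\]
By Friedl and Vidussi \cite[Theorem 1.2]{FV2}, there is a unitary representation $\beta$ whose twisted polynomial is non-zero and has degree $(2g(K)-1)\dim\beta$. Taking $\rho=\beta\oplus\bar\beta$, we get $\deg\TT_K\ge4g(K)-2$. The opposite inequality is \cite[Theorem 1.3]{DFJ}.
\end{proof}

\begin{rem}
Dunfield, Friedl and Jackson also make a weaker conjecture \cite[Conjecture 1.7]{DFJ}. Its fibering assertion is that $K$ is fibered if the twisted polynomial is monic along the whole curve of characters through the holonomy. Our relations use that the meridians are parabolic, and Theorem A does not decide this assertion.
\end{rem}

\section{Appendix}

\noindent(I) \emph{Proof of Lemma \ref{ess}.}
Call an unoriented two-string tangle \emph{firm} if its double branched cover is irreducible and has incompressible boundary. A horizontal sum of vertical twists $\sigma^k$, $k\ne0$, is firm if at least two of them have $|k|\ge2$. Indeed, its cover is Seifert fibered over a disc with at least two singular fibers.

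A firm tangle remains firm if we add another firm tangle or a single crossing, horizontally or vertically, or if we add $\sigma^k$ with $|k|\ge2$ horizontally. A single crossing does not change the cover. In the other cases the new cover is obtained by gluing the old cover or covers, along incompressible tori, to a pair of pants times $S^1$ or to a cable space.

It follows that the inside of each sphere in the lemma is firm. The outside of $k$ periods is a product of $n-k$ periods, and so is firm. The outside of each of the other spheres is obtained from the outside of one period by the additions just described. So each sphere lifts to a torus that is incompressible on both sides. A compressing disc for the sphere would lift to one for this torus.\qed

\medskip
\noindent(II) \emph{Proof of Lemma \ref{part}.}
Call $\sum_{k\in I}\zeta^k$ the \emph{weight} of a subset $I\subset\ZZ/n$. For distinct primes $p,q$ dividing $n$, the set of elements of order $p$ has weight $-1$, and the set of elements of order $pq$ has weight $1$. A coset of a non-trivial subgroup has weight $0$.

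Let $Q\ge10|\Pi|$ be a product of sufficiently many distinct odd primes, among them $3$ and $5$. Let $n$ be a large odd multiple of $Q$, and let $H$ be the subgroup of order $Q$. Using disjoint sets of weight $\pm1$ as above, assign to each $\pi\ne\pi_0$ a subset of $H$ of weight $-r_\pi$. Assign the rest of $H$ to $\pi_0$. Since $H$ has weight $0$ and $\sum r_\pi=1$, this rest has weight $1-r_{\pi_0}$.

Write $n-1=L\sum m_\pi+c$ with $0\le c<\sum m_\pi$. The required sizes $e_\pi+Lm_\pi+cr_\pi$ add up to $n$, and each tends to infinity with $n$. Divide one coset of $H$, other than $H$ itself, into $Q/5$ cosets of the subgroup of order $5$. Give at most two of these to each $\pi\ne\pi_0$, so that the number of elements it still lacks is divisible by $3$. Give the others to $\pi_0$. There remain $n-2Q$ elements, so the number lacked by $\pi_0$ is also divisible by $3$. For large $n$ all these numbers are non-negative. Fill them with the remaining cosets of the subgroup of order $3$. None of these cosets changes a weight.\qed

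\end{document}
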